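# The Kramers–Langer law for the stochastic damped wave equation in one and two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Langer's formula for the metastable transition rate of the stochastic damped wave equation with space-time white noise, on a torus of dimension one or two and of any size. The formula includes the renormalised determinant and the translation zero modes of the saddle. We obtain sharp asymptotics for the spectral gap, the transition frequency and the transition time. In particular, the transmission coefficient of the hyperbolic $\phi^4$ model tends to $\sqrt{1+\gamma^2/4}-\gamma/2$. This answers a question of Barashkov and Laarne in these dimensions. The proof rests on the PT symmetry of Hérau, Hitrik and Sjöstrand.

## 1. Introduction

### 1.1 The problem and previous results

Consider, on $\mathbb T=(\mathbb R/L\mathbb Z)^d$, the equation
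$$\partial_t^2u+\gamma\partial_tu-\Delta u+{:}V'(u){:}=\sqrt{2\gamma\varepsilon}\,\xi ,\tag{1}$$
where $\xi$ is space-time white noise and $V$ has several wells. Langer [La] predicted the rate of transitions between the wells as $\varepsilon\to0$. The best rigorous results known to us are the following.

* **Finite dimensions.** The small eigenvalues of the kinetic Langevin generator were computed by Hérau, Hitrik and Sjöstrand [HHS], and more generally in [BLM]. The mean transition time was computed by Lee, Ramil and Seo [LRS]. In these works the dimension is fixed.
* **Reversible SPDEs.** Sharp transition times are known for $d=1$ [BG], and for the renormalised Allen–Cahn equation with $d=2$, $L<2\pi$ [BDW]. Brooks and Di Gesù [BD] obtained the sharp spectral gap for regular potentials with nondegenerate critical points.
* **Relaxation for (1).** Barashkov, Di Gesù and Laarne [BDL] proved lower bounds on the $L^2$ relaxation rate of singular wave dynamics. These do not give low-temperature asymptotics.
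* **Transitions for (1).** For the $\phi^4$ potential and $L<2\pi$, the frequency of crossings of $\{\int u=0\}$ was computed in [NV] for $d=1$ and by Barashkov and Laarne [BL] for $d=2,3$. This overcounts the transitions. The correcting factor is called the *transmission coefficient*. It is computed in [BL] for $\gamma=0$, $d=2$, and its computation for $\gamma>0$, in any dimension, is posed there as an open problem.

We treat $d=1,2$ and every fixed $\gamma>0$. We do not treat $d=3$.

### 1.2 Setting

Let $V$ be a polynomial of even degree $n\ge4$ with positive leading coefficient, such that $V''\neq0$ at the zeros of $V'$. Let $M$ be its set of local minima, viewed as constant functions. Put $W(r)=V(r)-r^2/2$ and
$$S(\varphi)=\tfrac12\|\varphi\|_{H^1}^2+\int W(\varphi),\qquad H(\varphi,p)=S(\varphi)+\tfrac12\|p\|_{L^2}^2 .$$
The Hessian of $S$ at $q$ is $S''(q)=-\Delta+V''(q)$.

Let $E_N\subset L^2(\mathbb T)$ be the space of real trigonometric polynomials of degree at most $N$, and $P_N$ the projection onto it. Let $X$ be the centred Gaussian field in $E_N$ with covariance $(1-\Delta)^{-1}$. Fix Wick constants $w_N$ such that $\theta_N=w_N-\mathbb EX(x)^2$ converges. For $d=1$ this allows $w_N=0$. For a polynomial $Y$ put ${:}Y(u){:}=(e^{-\varepsilon w_N\partial^2/2}Y)(u)$, and let
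$$U(u)=\tfrac12\|u\|_{H^1}^2+\int{:}W(u){:}\,.$$
The Galerkin approximation of (1) is the diffusion $z_t=(u_t,p_t)\in E_N^2$ given by
$$du=p\,dt,\qquad dp=-(\nabla U(u)+\gamma p)\,dt+\sqrt{2\gamma\varepsilon}\,dB .$$
It preserves $\rho=\mu\otimes\mathrm N(0,\varepsilon I)$, where $\mu\propto e^{-U/\varepsilon}du$. Its semigroup on $L^2(\rho)$ is $e^{-tK}$, with
$$K=-p\cdot\nabla_u+(\nabla U+\gamma p)\cdot\nabla_p-\gamma\varepsilon\Delta_p .$$
The operator $K$ is maximally accretive, $C_c^\infty$ is a core, and its domain is $\{f\in L^2:Kf\in L^2\}$ [HN, Ch. 5].

**Convention.** Throughout, $\varepsilon$ is small and $N\ge1/\varepsilon$. The constants $c,C>0$ do not depend on $\varepsilon$ or $N$. The symbols $o(1)$ and $\sim$ refer to $\varepsilon\to0$, uniformly in $N$.

### 1.3 Results

**Theorem 1.** For every $L$, the operator $K$ has a spectral projection $Q$ of rank $|M|$ such that
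$$\|e^{-tK}(1-Q)\|\le Ce^{-ct}\qquad(t\ge0).$$
On $\operatorname{Ran}Q$, the operator $K$ is diagonalisable, and its eigenvalues are real and lie in $[0,e^{-c/\varepsilon}]$.

Now let $M=\{m_-,m_+\}$. Let $\sigma$ be the infimum of $\max S$ over paths in $H^1$ from $m_-$ to $m_+$. We assume nondegeneracy modulo translations:

**(H)** At each critical point $q$ with $S(q)=\sigma$, the operator $S''(q)$ has exactly one negative eigenvalue, and its kernel is spanned by the $\partial_iq$.

Let $O_\pm$ be the component of $\{S<\sigma\}$ containing $m_\pm$, and $\overline O_\pm$ its closure in $H^1$. We show in Lemma 9 that $\mathcal G=\overline O_+\cap\overline O_-$ is a nonempty finite union of translation orbits of critical points.

For such an orbit $\Gamma\ni q$, or for $\Gamma=\{m_\pm\}$, let $T_q$ be the $L^2$ projection onto $\ker S''(q)$. Let $|\Gamma|$ be the volume of $\Gamma$ in the $L^2$ metric, equal to $1$ for a point. Define
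$$\mathcal D(q)=\lim_{N\to\infty}\frac{\det_{E_N}P_N(|S''(q)|+T_q)}{\det_{E_N}(1-\Delta)}\,e^{-w_N\int W''(q)},\qquad Z_\Gamma=\frac{|\Gamma|\,e^{-S(q)/\varepsilon}}{(2\pi\varepsilon)^{\dim\Gamma/2}\sqrt{\mathcal D(q)}}.$$
The limit exists in $(0,\infty)$. Indeed, $(1-\Delta)^{-1}$ is Hilbert–Schmidt, so up to a convergent factor it is a Carleman–Fredholm determinant.

Write $Z_\pm$ for $Z_{\{m_\pm\}}$, and $-\alpha_\Gamma$ for the negative eigenvalue on $\Gamma$. Langer's rates are
$$k_\pm=\sum_{\Gamma\subset\mathcal G}\frac{\kappa_\Gamma}{2\pi}\frac{Z_\Gamma}{Z_\pm},\qquad \kappa_\Gamma=\sqrt{\alpha_\Gamma+\gamma^2/4}-\gamma/2 .$$
Put $\rho_\pm=Z_\pm/(Z_++Z_-)$ and $\nu=\rho_+k_+=\rho_-k_-$.

To define transitions, fix closed translation-invariant sets $C_\pm\subset H^{-2}$ at positive distance from each other, with $C_\pm\cap\overline O_\mp=\emptyset$. Let $A_\pm\subset C_\pm\cap E_N$ be closed sets with $\mu(A_\pm)\sim\rho_\pm$. Small $H^{-2}$ balls around $m_\pm$ qualify. Let $\eta_t=1$ if the last of the two sets visited by $u$ up to time $t$ is $A_+$, and $\eta_t=0$ otherwise. Let $\mathcal T(t)$ count the jumps of $\eta$ from $1$ to $0$ in $(0,t]$.

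**Theorem 2.** Assume (H).

(a) The nonzero small eigenvalue of $K$ satisfies $\lambda\sim k_++k_-$.

(b) For the stationary process, $\mathbb E\mathcal T(t)/t$ does not depend on $t$ and is $\sim\nu$.

(c) Suppose $S(m_+)\ge S(m_-)$. Start from $\rho$ conditioned on $u\in A_+$, and let $\tau$ be the hitting time of $A_-$. Then $k_+\tau$ converges in law to a standard exponential variable, and $\mathbb E\tau\sim1/k_+$.

**Corollary 3.** Let $V(r)=r^4/4-r^2/2$ and $L<2\pi$. Then (H) holds, and the frequency of transitions, counted in both directions, is asymptotic to
$$\Big(\sqrt{1+\tfrac{\gamma^2}4}-\tfrac\gamma2\Big)\cdot\frac1{2\pi}\prod_{|k|\le N}\left(\frac{|2\pi k/L|^2+2}{\big||2\pi k/L|^2-1\big|}\right)^{1/2}e^{-3w_NL^d/2}\,e^{-L^d/(4\varepsilon)} .$$
The expression after the dot is the crossing frequency of [NV, BL]. Hence the transmission coefficient tends to $\sqrt{1+\gamma^2/4}-\gamma/2$.

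Stationary solutions of (1) are constructed as limits of Galerkin approximations; see [GKOT], and [To] for general polynomials. The next statement uses only this convergence.

**Corollary 4.** Assume (H). Suppose that, for each small $\varepsilon$, the stationary Galerkin processes converge in law in $C(\mathbb R_+;H^{-2}\times H^{-2})$ to a Markov process with semigroup $\mathsf P_t$. Then, in $L^2$ of its invariant measure,
$$\|\mathsf P_t-1\otimes1-e^{-\lambda t}Q_1\|\le Ce^{-ct},$$
where $Q_1$ is a projection of rank one and $\lambda\sim k_++k_-$. Theorem 2(c) also holds for the limit process when $A_\pm$ are small closed $H^{-2}$ balls.

### 1.4 Method

Let $Jf(u,p)=f(u,-p)$. Then $K^*=JKJ$, so $K$ is self-adjoint for the indefinite form
$$[f,g]=\langle Jf,g\rangle_{L^2(\rho)} .$$
The key idea of [HHS] is that this form is positive definite on the slow spectral subspace. We show that both the small eigenvalue and the transition frequency are determined by $[Kf,f]$ up to an error $O(\|Kf\|^2)$, for a suitable test function $f$. No hypoelliptic regularity is needed, which is what permits estimates uniform in $N$.

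We also use the following ideas.

* The modified norm comes from [DMS]. Robbe [Ro] combined hypocoercivity with PT symmetry in finite dimensions.
* Replacing semiconvexity by a logarithmic Sobolev inequality is due to [BDL]. We need a defective version with the right dependence on $\varepsilon$.
* The localisation in Proposition 8 is a renormalised counterpart of that in [BD].
* Test functions of error-function type go back to Kramers and Langer; see [BLM].

## 2. Estimates on the Gibbs measure

### 2.1 The action

Write $|\cdot|_*$ for the norm of $H^{-2}$ or $H^{-2}\times H^{-2}$. The functional $S$ is coercive, and $\int W(\varphi)$ is weakly sequentially continuous on $H^1$ with compact gradient. So $S$ satisfies the Palais–Smale condition, and the sublevel sets of $S$ and $H$ are $|\cdot|_*$-compact. Moreover,
$$|z_j-z|_*\to0,\quad\limsup H(z_j)\le H(z)<\infty\quad\Longrightarrow\quad z_j\to z\ \text{ in }H^1\times L^2,\tag{2}$$
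because the Hilbert norms then converge.

Critical points are smooth. If $q$ is a nonconstant critical point, some $\partial_iq$ is a sign-changing element of $\ker S''(q)$, so $S''(q)$ has a negative eigenvalue. Thus *every critical point outside $M$ has a negative direction*. By (2), each $m\in M$ is the unique minimiser of $S$ on a small $|\cdot|_*$-ball.

### 2.2 Wick powers

Define ${:}X^j{:}$ with the constant $w_N$. Then for $\varphi\in E_N$,
$${:}Y(\varphi+\sqrt\varepsilon X){:}=\sum_j\frac{\varepsilon^{j/2}}{j!}Y^{(j)}(\varphi)\,{:}X^j{:}\,.$$
For $1\le N'\le N$ let $X'=P_{N'}X$, Wick ordered with the constant $\mathbb EX'(x)^2+\theta_N=O(1+\log N')$. We use the standard Gaussian estimates [Si, DD]: for $s>0$ there is $\beta>0$ such that, for $j\le n$ and $t\ge2$,
$$\|{:}X^j{:}\|_{L^t(\mathbb P;H^{-s})}\le Ct^{j/2},\qquad\|{:}X^j{:}-{:}X'^j{:}\|_{L^t(\mathbb P;H^{-s})}\le Ct^{j/2}N'^{-\beta}.\tag{3}$$
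They hold for any covariance $(a-\Delta)^{-1}$ with $a>0$. They are unaffected by bounded changes of the Wick constant. After decreasing $\beta$, they give for each $r>0$
$$\mathbb P\big(\varepsilon^{j/2}\|{:}X^j{:}-{:}X'^j{:}\|_{H^{-s}}>r\big)\le C\exp(-c_rN'^{\beta}/\varepsilon).\tag{4}$$
We also use the product estimate, valid for $d\le2$,
$$\|hw\|_{H^{-s'}}\le C\|h\|_{H^1}\|w\|_{H^{-s}}\qquad(0<s<s'\le1).\tag{5}$$

For a polynomial $Y$, let $\Lambda_Y(u)$ be the least $\Lambda\ge0$ such that
$$\int{:}Y(u){:}\,h^2\ge-\tfrac12\|h\|_{H^1}^2-\Lambda\|h\|_{L^2}^2\qquad\text{for all }h\in H^1 .$$

**Lemma 5.** Let $Y$ have even degree at most $n$, bounded coefficients, and a fixed positive leading coefficient. For $u=\sqrt\varepsilon X$ and each $b>0$,
$$\mathbb Ee^{b\Lambda_Y(u)/\varepsilon}\le e^{C_b/\varepsilon},\qquad\mathbb Ee^{-b\int{:}Y(u){:}/\varepsilon}\le e^{C_b/\varepsilon}.$$

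*Proof.* This is Nelson's argument. For an integer $k\ge1$ take $N'=\min(N,\lceil e^{k/\varepsilon}\rceil)$. The Wick constant of $\sqrt\varepsilon X'$ is $O(k)$, so ${:}Y(\sqrt\varepsilon X'){:}\ge-Ck^{n/2}$ pointwise. By (5), $\Lambda_Y\le Ck^{n/2}$ unless ${:}Y(\sqrt\varepsilon X){:}-{:}Y(\sqrt\varepsilon X'){:}$ exceeds a fixed constant in $H^{-1/2}$. This difference vanishes if $N'=N$. Hence (4) gives
$$\mathbb P(\Lambda_Y>Ck^{n/2})\le C\exp(-ce^{\beta k/\varepsilon}).$$
Summing over $k$ proves the first bound. The second follows by taking $h=1$. ∎

Put $Z=\mathbb E\exp(-\varepsilon^{-1}\int{:}W(\sqrt\varepsilon X){:})$. Lemma 5 and Jensen's inequality give $|\log Z|\le C/\varepsilon$.

### 2.3 Laplace asymptotics

Fix $0<s_1<\dots<s_n<1$ and let $\mathcal X=\prod_{j=1}^nH^{-s_j}\times H^{-2}$. For $z=(u,p)\in E_N^2$ put $\mathbf z=(({:}u^j{:})_j,p)\in\mathcal X$. For $z=(\varphi,p)\in H^1\times L^2$ put $\hat z=((\varphi^j)_j,p)\in\mathcal X$.

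Near a critical point $q$ we use the coordinates and the size function
$$u=P_Nq+\sqrt\varepsilon X,\qquad p=\sqrt\varepsilon v,\qquad R=1+|v|_*+\sum_j\|{:}X^j{:}\|_{H^{-s_j}}^{1/j}.\tag{6}$$
When $X$ is Gaussian and $v$ is an independent standard Gaussian in $E_N$, (3) gives $\mathbb Ee^{cR^2}\le C$. Since $N\ge1/\varepsilon$, applying $P_N$ changes a fixed smooth function by $O(\varepsilon^2)$ in every $C^k$.

**Lemma 6.** Let $\mathcal C\subset H^{-2}\times H^{-2}$ be closed, let $G\ge0$ be continuous on $\mathcal C$, and let $k\ge0$.

(i) If $\mathbf C\subset\mathcal X$ is closed and lies over $\mathcal C$, then
$$\limsup\varepsilon\log\Big(Z\int_{\mathbf z\in\mathbf C}(1+\|\mathbf z\|)^ke^{-G/\varepsilon}d\rho\Big)\le-\inf_{\hat z\in\mathbf C}(H+G)(z).$$
The infimum is attained if it is finite.

(ii) Let $q$ be critical and let $\mathcal C$ be a neighbourhood of $z_0=(q,0)$. Suppose $G(z_0+z)=G_2(z)+O(|z|_*^3)$, where $G_2$ is a bounded quadratic form of finite rank. Suppose $z_0$ is the unique minimiser of $H+G$ on $\mathcal C$, with Hessian coercive on $H^1\times L^2$. For small fixed $r_0$, put $\mathcal O=\{\sqrt\varepsilon R\le r_0\}$. Then
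$$Z\int_{\mathcal O}e^{-G/\varepsilon}d\rho\sim Ie^{-S(q)/\varepsilon},\qquad I=\lim_N\mathbb E\,e^{-\frac12\int W''(q){:}X^2{:}-G_2(X,v)}\in(0,\infty),$$
$$Z\int_{\mathcal O}R^ke^{-G/\varepsilon}d\rho\le Ce^{-S(q)/\varepsilon},\qquad Z\int_{\mathcal C\setminus\mathcal O}(1+\|\mathbf z\|)^ke^{-G/\varepsilon}d\rho\le e^{-(S(q)+c)/\varepsilon}.$$

*Proof.* (i) Take $z=\sqrt\varepsilon(X,v)$ Gaussian. By (4), the continuous functions $(((P_{N'}u)^j)_j,p)$ of $z$ are exponentially good approximations of $\mathbf z$ as $N'\to\infty$. On bounded subsets of $H^1\times L^2$ they converge uniformly to $\hat z$, by the compact Sobolev embedding. The extended contraction principle [DZ, Thm 4.2.23] therefore gives a large deviation principle for $\mathbf z$, as in [HW]. Its good rate function is $\frac12\|z\|_{H^1\times L^2}^2$ at $\hat z$, and $+\infty$ elsewhere.

The quantity $\int{:}W(u){:}$ is continuous in $\mathbf z$, and Lemma 5 supplies the moment condition for Varadhan's upper bound [DZ, §4.3]. This proves the case $k=0$. Hölder's inequality and (3) give the general case. The infimum is attained because sublevel sets of $H$ are compact and $z\mapsto\hat z$ is continuous on them.

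(ii) We have
$$\varepsilon^{j/2}{:}X^j{:}=\sum_i\binom ji(-P_Nq)^{j-i}\,{:}u^i{:}\,.\tag{7}$$
So $z\in\mathcal O$ whenever $\mathbf z$ lies in a certain fixed neighbourhood of $\hat z_0$. The last bound now follows from (i).

On $\mathcal O$, apply the Cameron–Martin shift (6). The density of $Ze^{-G/\varepsilon}\rho$ with respect to the Gaussian law of $(X,v)$ is
$$\exp\Big(-\frac{S(q)}\varepsilon-\frac12\int W''(q){:}X^2{:}-G_2(X,v)+O(\sqrt\varepsilon R^3)\Big).$$
The expectation of the quadratic exponential converges, being given by a Carleman–Fredholm determinant. The same holds for its $(1+c)$-th power, because coercivity is an open condition. The error term tends to zero in probability and is at most $Cr_0R^2$ on $\mathcal O$. For small $r_0$, Hölder's inequality gives uniform integrability, also with the weight $R^k$. Since $\mathbb P(\mathcal O)\to1$, the first two claims follow. ∎

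## 3. The overdamped operator

Let $D=\sqrt\varepsilon\nabla_u$. Its adjoint in $L^2(\mu)$ has components $D_e^*=-D_e+\varepsilon^{-1/2}\partial_eU$. The operator $\mathcal A=D^*D$ is essentially self-adjoint on $C_c^\infty(E_N)$. It has compact resolvent, since the leading part of $U$ is positive definite on $E_N$.

We record some Gaussian tools. Let $X$ have covariance $(a-\Delta)^{-1}$, and let $u=m+\sqrt\varepsilon X$ with $m$ constant. The Malliavin gradient satisfies $|\mathsf Df|^2=\varepsilon\|(a-\Delta)^{-1/2}\nabla f\|^2$. These quantities are comparable for different $a$, and $|\mathsf Df|\le|Df|$ when $a=1$. The number operator $\mathcal N=\mathsf D^*\mathsf D$ satisfies
$$\mathcal N{:}X^j{:}=j\,{:}X^j{:}+\theta j(j-1)\,{:}X^{j-2}{:}\,,\qquad\theta=w_N-\mathbb EX(x)^2=O(1).\tag{8}$$
Suppose $\mu$ has density $e^{-F}/\mathbb Ee^{-F}$ with respect to the law of $u$, and put $f^\flat=fe^{-F/2}(\mathbb Ee^{-F})^{-1/2}$. Integrating by parts and dropping the nonnegative term containing $|\mathsf DF|^2$ gives
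$$\int|\mathsf Df|^2d\mu\ge\mathbb E|\mathsf Df^\flat|^2+\tfrac12\mathbb E[(f^\flat)^2\mathcal NF].\tag{9}$$
We use Gross's inequality $\operatorname{Ent}(g^2)\le2\mathbb E|\mathsf Dg|^2$, and the entropy inequality, valid for any probability measure,
$$\mathbb E[\Psi g^2]\le\operatorname{Ent}(g^2)+\mathbb Eg^2\,\log\mathbb Ee^\Psi.\tag{10}$$

**Lemma 7.** Take $a=1$ and $m=0$. If $\|f\|_{L^2(\mu)}=1$, then both $\operatorname{Ent}_\mu(f^2)$ and the Gaussian entropy $\operatorname{Ent}((f^\flat)^2)$ are at most $4\|Df\|^2+C/\varepsilon$.

*Proof.* Here $F=\varepsilon^{-1}\int{:}W(u){:}$. Let $g=f^\flat$ and $t\in\{0,1\}$. By (9), Gross's inequality and (10),
$$4\|Df\|^2\ge2\operatorname{Ent}(g^2)+2\mathbb E[g^2\mathcal NF]\ge\operatorname{Ent}(g^2)+t\,\mathbb E[g^2F]-\log\mathbb Ee^{tF-2\mathcal NF}.$$
By (8), $2\mathcal NF-tF=\varepsilon^{-1}\int{:}Y(u){:}$ with $Y=2rW'+2\varepsilon\theta W''-tW$. This polynomial has positive leading coefficient, so the logarithm is at most $C/\varepsilon$ by Lemma 5. It remains to note that $\operatorname{Ent}_\mu(f^2)=\operatorname{Ent}(g^2)+\mathbb E[g^2F]+\log Z$. ∎

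**Proposition 8.**

(i) $\|D^2\phi\|\le C\|(1+\mathcal A)\phi\|$, where $D^2\phi$ carries the Hilbert–Schmidt norm.

(ii) The first $|M|$ eigenvalues of $\mathcal A$ are at most $e^{-c/\varepsilon}$. All others are at least $c$.

*Proof.* (i) Let $\Lambda=\Lambda_{W''}$, so that $\nabla^2U\ge-\Lambda$. Lemma 5 and the Cauchy–Schwarz inequality give $\int e^{\Lambda/\varepsilon}d\mu\le e^{C/\varepsilon}$. Apply (10) under $\mu$ with $\Psi=\Lambda/\varepsilon$, and Lemma 7, to the function $|D\phi|$. This gives
$$\int\Lambda|D\phi|^2d\mu\le4\varepsilon\|D^2\phi\|^2+C\|D\phi\|^2 .$$
Bochner's identity $\|\mathcal A\phi\|^2=\|D^2\phi\|^2+\int\nabla^2U(D\phi,D\phi)\,d\mu$ now proves (i).

(ii) Take smooth cutoffs of small disjoint $|\cdot|_*$-balls around the points of $M$. By Lemma 6(ii) with $G=0$, their Rayleigh quotients are exponentially small. This proves the upper bound.

Suppose the next eigenvalue tends to $0$ along a sequence $\varepsilon\to0$. We can then choose $f$ with $\|f\|=1$ and $\|Df\|\to0$, subject to any $|M|$ linear conditions. For $\varphi\in H^1$ put
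$$f_\varphi=f\cdot\chi\Big(r^{-2}\sum_j\|{:}u^j{:}-\varphi^j\|_{H^{-s_j}}^2\Big).$$
Here $\chi$ is a smooth cutoff equal to $1$ near $0$, and $r=r(\varphi)$ is small and independent of $\varepsilon$ and $f$. The derivative of ${:}u^j{:}$ in direction $h$ is $jh\,{:}u^{j-1}{:}$. By (5), the cutoff therefore has Malliavin gradient $O(\sqrt\varepsilon)$, so $\|\mathsf Df_\varphi\|\to0$. We claim that $\|f_\varphi\|\to0$ for every $\varphi$.

*Case $\varphi\notin M$.* There is a trigonometric polynomial $e$ with $S'(\varphi)e>0$ or $\langle e,S''(\varphi)e\rangle<0$. Both $\partial_eU$ and $\partial_e^2U$ are continuous functions of the Wick powers. So for small $r$, either $\partial_eU\ge c$ or $\partial_e^2U\le-c$ on the support of $f_\varphi$. The claim follows from $|D_ef_\varphi|\le C|\mathsf Df_\varphi|$ and the identities
$$\int\partial_eU\,f_\varphi^2\,d\mu=2\sqrt\varepsilon\langle f_\varphi,D_ef_\varphi\rangle,\qquad\|D_ef_\varphi\|^2+\int\partial_e^2U\,f_\varphi^2\,d\mu=\|D_e^*f_\varphi\|^2\ge0 .$$

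*Case $\varphi=m\in M$.* Use (9) with $a=V''(m)$ and
$$F=\sum_{j\ge3}\frac{\varepsilon^{j/2-1}}{j!}W^{(j)}(m)\int{:}X^j{:}\,.$$
Impose the linear condition $\mathbb Ef_m^\flat=0$. Let $\Psi$ equal $|\mathcal NF|$ on the support of the cutoff and $0$ elsewhere. By (7) and (8), on this support $\Psi\le C\sqrt\varepsilon R^3\le r'R^2$, where $r'$ is as small as we wish if $r$ is small. (Here $v=0$ in $R$.) Hence $\mathbb Ee^{2\Psi}\to1$. By (10) and Gross's inequality,
$$\mathbb E[\Psi(f_m^\flat)^2]\le\mathbb E|\mathsf Df_m^\flat|^2+o(1).$$
Now (9) and the Gaussian Poincaré inequality give
$$\|\mathsf Df_m\|^2\ge\tfrac12\mathbb E|\mathsf Df_m^\flat|^2-o(1)\ge\tfrac12\|f_m\|^2-o(1).$$
This proves the claim.

The set $\{(\varphi^j)_j:\|\varphi\|_{H^1}\le b\}$ is compact. By the claim, it has an open neighbourhood whose $f^2\mu$-probability tends to $0$. Let $B$ be the complementary event. By the large deviation principle in the proof of Lemma 6, its Gaussian probability satisfies $\mathbb P(B)\le e^{-(b^2/2-o(1))/\varepsilon}$. Lemma 7 and (10) give
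$$\int_Bf^2d\mu\le\frac{\operatorname{Ent}((f^\flat)^2)+\log2}{\log(1/\mathbb P(B))}\le\frac C{b^2}+o(1),$$
with $C$ independent of $b$. For large $b$ this contradicts $\|f\|=1$. ∎

## 4. Proof of Theorem 1

Let $\Pi$ be the orthogonal projection of $L^2(\rho)$ onto the first $|M|$ eigenfunctions of $\mathcal A$. In the variable $v=p/\sqrt\varepsilon$,
$$-K=\big(v\cdot D-\varepsilon^{-1/2}\nabla U\cdot\nabla_v\big)+\gamma(\Delta_v-v\cdot\nabla_v).$$
The first bracket is antisymmetric. For functions of $u$ alone, $K\phi=-v\cdot D\phi=-K^*\phi$. Hence
$$\delta_\varepsilon:=\|K\Pi\|=\|K^*\Pi\|\le e^{-c/\varepsilon}.$$

**A Lyapunov functional.** For real $f$, let $f_0$ and $\mathbf j$ be the averages of $f$ and $vf$ over $v$. Put $f_\perp=f-f_0$, $\phi=(1+\mathcal A)^{-1}f_0$, and
$$\mathcal B(f)=\langle\mathbf j,D\phi\rangle=\langle f,v\cdot D\phi\rangle .$$
Then $\|\mathbf j\|\le\|f_\perp\|$ and $|\mathcal B(f)|\le\|f\|^2/4$.

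Let a dot denote the derivative in the direction $\dot f=-Kf$. For $f\in C_c^\infty$ we have $\dot f_0=-D^*\mathbf j$ and
$$-K^*(v\cdot D\phi)=\mathcal A\phi-(v\otimes v-I):D^2\phi-\gamma\,v\cdot D\phi .$$
Therefore
$$\dot{\mathcal B}=\langle f_0,\mathcal A\phi\rangle-\langle f_\perp,(v\otimes v-I):D^2\phi\rangle-\gamma\langle\mathbf j,D\phi\rangle-\langle\mathbf j,D(1+\mathcal A)^{-1}D^*\mathbf j\rangle .$$
Since $\|(v\otimes v-I):D^2\phi\|^2=2\|D^2\phi\|^2$, Proposition 8 gives
$$\dot{\mathcal B}\ge c(\|f_0\|^2-\|\Pi f\|^2)-C\|f_\perp\|\|f_0\|-\|f_\perp\|^2 .$$
Also
$$\langle Kf,f\rangle=\gamma\varepsilon\|\nabla_pf\|^2\ge\gamma\|f_\perp\|^2.\tag{11}$$
So for a small fixed $b>0$, the form $\mathcal M(f)=\|f\|^2-b\mathcal B(f)$ is equivalent to $\|f\|^2$ and satisfies
$$\dot{\mathcal M}\le-c\|f\|^2+C\|\Pi f\|^2.\tag{12}$$
Both (11) and (12) extend from the core to the domain of $K$.

**The projection.** The operator $K'=(1-\Pi)K(1-\Pi)$ differs from $K$ by a bounded operator of norm at most $3\delta_\varepsilon$. It vanishes on $\operatorname{Ran}\Pi$ and preserves $\ker\Pi$. By (12), its semigroup on $\ker\Pi$ is bounded by $Ce^{-2c_1t}$ for some $c_1>0$. So its resolvent is uniformly bounded on the circle $|\zeta|=c_1$. By the resolvent identity, the Riesz projection $Q$ of $K$ for this circle exists and satisfies
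$$\|Q-\Pi\|\le C\delta_\varepsilon.\tag{13}$$
Thus $Q$ has rank $|M|$. On the invariant subspace $\ker Q$ we have $\|\Pi f\|\le C\delta_\varepsilon\|f\|$, so (12) gives $\|e^{-tK}(1-Q)\|\le Ce^{-ct}$. Integrating in $t$,
$$\|(1-Q)f\|\le C\|Kf\|.\tag{14}$$

**PT symmetry.** We have $J\Pi=\Pi$. By (13), $[f,f]=(1+o(1))\|f\|^2$ on $\operatorname{Ran}Q$. So $[\cdot,\cdot]$ is an inner product there, and $K$ is self-adjoint for it. Hence $K$ is diagonalisable on $\operatorname{Ran}Q$ with real eigenvalues. They are nonnegative by accretivity. They are at most $2\delta_\varepsilon$, because $\|Kf\|\le2\|\Pi Kf\|\le2\delta_\varepsilon\|f\|$ on $\operatorname{Ran}Q$. ∎

We also note that $Q^*=JQJ$, since the circle is invariant under complex conjugation.

## 5. An approximate eigenfunction

From now on we assume (H).

### 5.1 Geometry near the saddles

By the Palais–Smale condition and (H), the critical points at level $\sigma$ form finitely many orbits. Each orbit $\Gamma$ is a compact manifold of smooth functions, with tangent space $\ker S''(q)$ at $q$.

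The implicit function theorem gives a smooth translation-equivariant retraction $u\mapsto q(u)\in\Gamma$ of a $|\cdot|_*$-neighbourhood of $\Gamma$, defined by $T_{q(u)}(u-q(u))=0$. Its derivative at $q\in\Gamma$ is $T_q$. Let $e_q$ be a normalised ground state of $S''(q)$, with the same sign along $\Gamma$. Put
$$x=\langle u-q(u),e_{q(u)}\rangle,\qquad y=\langle p,e_{q(u)}\rangle .$$
Let $B_r$ be the open $|\cdot|_*$-neighbourhood of $\mathcal G$ of radius $r$.

**Lemma 9.** We have $\{S\le\sigma\}=\overline O_+\cup\overline O_-$, and both $\overline O_\pm$ are $|\cdot|_*$-compact. The set $\mathcal G$ is a nonempty union of critical orbits at level $\sigma$. The signs of the $e_q$ can be chosen so that, for small $r$, the conditions $H(\varphi,p)\le\sigma$ and $\varphi\in(\overline O_\pm\setminus\mathcal G)\cap B_{2r}$ imply
$$\pm x>0,\qquad|y|\le(1+o_r(1))\sqrt{\alpha_\Gamma}\,|x|.$$

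*Proof.* The minima are nondegenerate, so $\sigma>S(m_\pm)$. By the Palais–Smale condition, $S$ attains its infimum on each component of $\{S<\sigma\}$, necessarily at a point of $M$. So $\{S<\sigma\}=O_+\sqcup O_-$, and $m_\pm$ is the unique minimiser on $O_\pm$.

No point at level $\sigma$ is a local minimum, so each lies in $\overline O_+\cup\overline O_-$. Near a regular point, $\{S<\sigma\}$ is diffeomorphic to a half-ball, so such a point lies in only one closure. Thus $\mathcal G$ consists of critical points at level $\sigma$. It is translation invariant.

For compactness, let $\varphi_j\in O_+$ converge weakly to $\varphi$. If a subsequence converges strongly, then $\varphi\in\overline O_+$. Otherwise $S(\varphi)<\sigma$ by (2). For large $j$, $S$ is then convex on the segment $[\varphi_j,\varphi]$, because its second derivative is at least $\|\nabla(\varphi_j-\varphi)\|_{L^2}^2-C\|\varphi_j-\varphi\|_{L^2}^2$. Hence $\varphi\in O_+$. The same argument applies to $O_-$.

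If $\mathcal G$ were empty, the compact sets $\overline O_\pm$ would have disjoint open $|\cdot|_*$-neighbourhoods. These would cover $\{S\le\sigma+\delta\}$ for some $\delta>0$, contradicting the definition of $\sigma$.

Finally, let $\varphi\in B_{2r}$ and $H(\varphi,p)\le\sigma$. Write $\varphi=q+xe_q+h$ with $q=q(\varphi)$. By (2), $x$ and $\|h\|_{H^1}$ are $o_r(1)$. Taylor's formula and (H) give
$$\|p\|_{L^2}^2+c\|h\|_{H^1}^2\le(1+o_r(1))\alpha_\Gamma x^2 .$$
This bounds $y$, and shows that $x\ne0$ if $\varphi\notin\mathcal G$. In that case $t\mapsto S(q+xe_q+th)$ is convex on $[0,1]$ and less than $\sigma$ at $t=0$. So $\varphi$ lies in the closure of the component containing $q+xe_q$. On each orbit this component depends only on the sign of $x$. Both components must occur, since the orbit lies in $\mathcal G$. ∎

### 5.2 The test function

Near an orbit $\Gamma\subset\mathcal G$ write $\alpha=\alpha_\Gamma$ and $\kappa=\kappa_\Gamma$, so that $\kappa(\kappa+\gamma)=\alpha$. Define
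$$\ell=b\big((\kappa+\gamma)x+y\big),\qquad b=\sqrt{\kappa/\gamma}.$$
The quadratic form $-\alpha x^2+y^2+2\ell^2$ has determinant
$$2b^2(\kappa+\gamma)^2-\alpha(1+2b^2)=\alpha,\tag{15}$$
and its $y^2$ coefficient is positive. So it is positive definite.

Enlarge $C_\pm$ to contain small balls around $m_\pm$. Take $r$ so small that $B_{2r}$ avoids $C_\pm$. The two sets $C_\pm\cup(\overline O_\pm\setminus B_r)$ are at positive $|\cdot|_*$-distance. Using distance functions, choose bounded, translation-invariant, $|\cdot|_*$-Lipschitz functions $g_0$ and $\chi$ such that:

* $g_0=\pm1$ on these two sets;
* $0\le\chi\le1$, with $\chi=1$ on $B_r$ and $\chi=0$ outside $B_{2r}$.

Put
$$g(u,p)=\chi(u)\ell(u,p)+(1-\chi(u))g_0(u).$$
Since $\kappa+\gamma>\sqrt\alpha$, Lemma 9 shows that $\pm g(\varphi,p)>0$ whenever $H(\varphi,p)\le\sigma$ and $\varphi\in\overline O_\pm\setminus\mathcal G$.

For small $\delta\in(0,1)$ we have
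$$H+g^2\ge\sigma\ \text{ on }\{|g|\le\delta\},\qquad\text{with equality only on }\mathcal G\times\{0\}.\tag{16}$$
Indeed, a sequence of counterexamples with $\delta\to0$ would have a $|\cdot|_*$-limit point in $\{g=0,\ H\le\sigma\}=\mathcal G\times\{0\}$. By (2) the convergence would be strong. But in a strong neighbourhood of $\mathcal G\times\{0\}$, (16) follows from (15), (H) and Taylor's formula.

We also require $\sigma-\delta^2>\max S(m_\pm)$. Let $\zeta\in C_c^\infty((-\delta,\delta);[0,1])$ equal $1$ on $[-\delta/2,\delta/2]$. Define
$$f=\frac1{a_\varepsilon}\int_{-\infty}^g\zeta(s)e^{-s^2/2\varepsilon}ds,\qquad a_\varepsilon=\int_{\mathbb R}\zeta(s)e^{-s^2/2\varepsilon}ds\sim\sqrt{2\pi\varepsilon}.$$
Then $0\le f\le1$, with $f=1$ for $u\in C_+$ and $f=0$ for $u\in C_-$. The function $f$ is continuous on $H^{-2}\times H^{-2}$ and does not depend on $N$.

**Proposition 10.** The function $f$ lies in the domain of $K$, and
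$$\rho(f=1)\sim\rho_+,\qquad\rho(f=0)\sim\rho_-,\qquad\rho(|g|\le\delta)\le e^{-c/\varepsilon}\min\rho_\pm,\tag{17}$$
$$\|Kf\|^2=O(\varepsilon\nu),\qquad[Kf,f]\sim\nu.\tag{18}$$

*Proof.* **Masses.** By (16), $H\ge\sigma-\delta^2>\max S(m_\pm)$ on $\{|g|\le\delta\}$. On $\{\pm g\ge\delta\}$ the unique minimiser of $H$ is $(m_\pm,0)$. Lemma 6 with $G=0$ gives $Z\rho(\pm g\ge\delta)\sim Z_\pm$ and $Z\rho(|g|\le\delta)\le e^{-c/\varepsilon}\min Z_\pm$. Hence $Z\sim Z_++Z_-$, and (17) follows.

**The residual.** The function $g$ is locally Lipschitz in $u$ and affine in $p$. So, in the sense of distributions,
$$-Kf=a_\varepsilon^{-1}e^{-g^2/2\varepsilon}\big(\zeta(g)\,\mathfrak r+\gamma\varepsilon\zeta'(g)|\nabla_pg|^2\big),$$
$$\mathfrak r=p\cdot\nabla_ug-(\nabla U+\gamma p)\cdot\nabla_pg-\gamma|\nabla_pg|^2g .$$
Here $\nabla_pg=\chi bP_Ne_{q(u)}$ is bounded in every $C^k$. Thus $|\mathfrak r|\le C(1+\|\mathbf z\|)^2$, and $f$ lies in the domain of $K$.

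We must integrate the two translation-invariant functions $|Kf|^2$ and $\gamma\varepsilon|\nabla_pf|^2$. Both are supported in $\{|g|\le\delta\}$ and carry the factor $e^{-g^2/\varepsilon}$. By (16) and Lemma 6(i), the region $u\notin B_r$ contributes $O(e^{-c/\varepsilon}\nu)$.

**Zero modes.** Fix $q\in\Gamma\subset\mathcal G$, and work in the part of $B_r$ around $\Gamma$. The average over translations of
$$\omega(u)=\exp\big(-\|q(u)-q\|_{L^2}^2/2\varepsilon\big)$$
is a constant $\bar\omega\sim(2\pi\varepsilon)^{\dim\Gamma/2}/|\Gamma|$. Since $\rho$ is translation invariant, we may insert the factor $\omega/\bar\omega$ in both integrals.

Apply Lemma 6(ii) with $G=g^2+\frac12\|q(u)-q\|_{L^2}^2$. By (16), the unique minimiser of $H+G$ on the closed domain of integration is $(q,0)$. The Hessian there agrees with $(|S''(q)|+T_q)\oplus I$, except on the $(x,y)$-plane. On that plane both forms are positive definite with determinant $\alpha$, by (15). The determinant formula for finite-rank perturbations gives $I=\mathcal D(q)^{-1/2}$.

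The complement of $\mathcal O$ contributes an exponentially smaller amount. On $\mathcal O$ we have $g=\ell$ and $|g|\le\delta/2$, provided $r_0$ is small. There
$$\gamma\varepsilon|\nabla_pf|^2=(1+o(1))\frac\kappa{2\pi}e^{-g^2/\varepsilon}.$$
Summing over the orbits and using (11), we obtain
$$\langle Kf,f\rangle\sim\sum_\Gamma\frac{\kappa_\Gamma Z_\Gamma}{2\pi Z}\sim\nu .$$

**Cancellation on $\mathcal O$.** In the coordinates (6), $|u-q|_*+|p|_*=O(\sqrt\varepsilon R)$. The differences $q(u)-q$ and $e_{q(u)}-e_q$ obey the same bound in every $C^k$. The tangent spaces of $\Gamma$ are orthogonal to the ground states. Hence
$$x=\sqrt\varepsilon\langle X,e_q\rangle+O(\varepsilon R^2),\qquad p\cdot\nabla_ux=y+O(\varepsilon R^2),\qquad p\cdot\nabla_uy=O(\varepsilon R^2).$$
Expanding ${:}W'(u){:}$ in Wick powers of $X$ gives
$$\nabla U\cdot P_Ne_{q(u)}=\sqrt\varepsilon\langle X,S''(q)e_q\rangle+O(\varepsilon R^2)=-\alpha x+O(\varepsilon R^2).$$
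Therefore
$$\mathfrak r=b(\kappa+\gamma)y+b\alpha x-b\gamma y-\kappa\ell+O(\varepsilon R^2)=O(\varepsilon R^2),$$
because $\alpha=\kappa(\kappa+\gamma)$. So $|Kf|^2\le C\varepsilon R^4e^{-g^2/\varepsilon}$ on $\mathcal O$, and Lemma 6(ii) gives $\|Kf\|^2=O(\varepsilon\nu)$.

Finally, (11) gives $\|Jf-f\|\le2\|f_\perp\|=O(\sqrt\nu)$. Hence $[Kf,f]=\langle Kf,f\rangle+O(\sqrt\varepsilon\,\nu)$. ∎

## 6. Proof of Theorem 2

Since $\sigma>S(m_\pm)$, we have $\nu\le e^{-c/\varepsilon}\min\rho_\pm$.

### (a) The eigenvalue

Let $\tilde f=f-\int f\,d\rho$. By (17),
$$\|\tilde f\|^2=\int f\int(1-f)-\int f(1-f)\sim\rho_+\rho_- .$$
By (14) and (18), $\|(1-Q)\tilde f\|=o(\|\tilde f\|)$, so $[Q\tilde f,Q\tilde f]\sim\rho_+\rho_-$.

The vector $Q\tilde f$ is $[\cdot,\cdot]$-orthogonal to the eigenfunction $1$ in the two-dimensional space $\operatorname{Ran}Q$. It is therefore the other eigenfunction. Using $Q^*=JQJ$ and (14),
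$$\lambda[Q\tilde f,Q\tilde f]=[Kf,Q\tilde f]=[Kf,f]-[Kf,(1-Q)f]=[Kf,f]+O(\|Kf\|^2).$$
By (18), $\lambda\sim\nu/(\rho_+\rho_-)=k_++k_-$.

### (b) The transition frequency

Let $A=A_+\cup A_-$ and $\iota_\pm=1_{A_\pm}/\sqrt{\mu(A_\pm)}$. By (17), $\iota_+$ and $\iota_-$ are within $o(1)$ of $f/\sqrt{\rho_+}$ and $(1-f)/\sqrt{\rho_-}$ respectively. By (14), they are within $o(1)$ of $\operatorname{Ran}Q$. Together with (13), this gives
$$Q=\iota_+\otimes\iota_++\iota_-\otimes\iota_-+o(1)\tag{19}$$
in operator norm. By Theorem 1, $\|1_{A^c}e^{-t_0K}\|\le\frac12$ for a fixed large $t_0$.

The semigroup $\mathsf P_t^A$ killed on hitting $A$ is dominated pointwise by $1_{A^c}e^{-tK}$. Hence
$$\|\mathsf P_t^A\|\le Ce^{-ct}.\tag{20}$$
In particular $A$ is hit almost surely.

Let $h(z)$ be the probability, starting from $z$, of hitting $A_+$ before $A_-$. Under the stationary law, $f(z_t)+\int_0^tKf(z_s)\,ds$ is a continuous square-integrable martingale. Optional stopping and (20) give
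$$f-h=\int_0^\infty\mathsf P_t^AKf\,dt,\qquad\|f-h\|\le C\|Kf\|.\tag{21}$$

Run the stationary process for all $t\in\mathbb R$. The identity $K^*=JKJ$ says that $(u_{-t},-p_{-t})$ has the same law as $(u_t,p_t)$. Thus
$$\mathbb P(\eta_0=1\mid z_0)=Jh(z_0).$$
The process $\eta$ has finitely many jumps on bounded intervals, since paths are continuous and $A_\pm$ are disjoint and closed. At an upward jump $f=1$, and at a downward jump $f=0$. Therefore
$$\eta_t(1-f(z_t))-\eta_0(1-f(z_0))=-\int_0^t\eta_{s-}\,df(z_s)-\mathcal T(t).$$
The left side has mean zero. Taking expectations gives an exact identity, a version of the flux formula of transition path theory [EV]:
$$\mathbb E\mathcal T(t)/t=\mathbb E[\eta_0Kf(z_0)]=[h,Kf].$$
By (21) and (18), this equals $[f,Kf]+O(\|Kf\|^2)\sim\nu$.

### (c) The transition time

Now $\rho_-\ge c$ and $\rho_+\ge e^{-C/\varepsilon}$. By (17), (18) and the Cauchy–Schwarz inequality, $\|Kf\|_{L^1}\le e^{-c/\varepsilon}\rho_+$. Split the integral in (21) at $t=\varepsilon^{-2}$. Use $L^1$-contractivity before that time and (20) after it. This gives
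$$\|f-h\|_{L^1}\le e^{-c/\varepsilon}\rho_+.\tag{22}$$
So $\mathbb P(\eta_t=1)=\int h\,d\rho\sim\rho_+$. The events $\{u_t\in A_+\}\subset\{\eta_t=1\}$ therefore differ by probability $o(\rho_+)$.

Fix $\vartheta\in(0,1]$ and let $t=\vartheta/k_+$. By Theorem 1,
$$e^{-tK}=1\otimes1+e^{-\lambda t}(Q-1\otimes1)+o(1).$$
With part (a) and (19), this yields
$$1_{A_-^c}\,e^{-tK}\,1_{A_-^c}=a(\vartheta)\,\iota_+\otimes\iota_++o(1),\qquad a(\vartheta)=\rho_++\rho_-e^{-\vartheta/\rho_-}=1-\vartheta+O(\vartheta^2).\tag{23}$$
Consequently, for each fixed $j$,
$$\mathbb P(\eta_0=\eta_t=\dots=\eta_{jt}=1)=\rho_+\big(a(\vartheta)^j+o(1)\big).$$
Part (b) controls visits to $A_-$ between the observation times:
$$\mathbb P(\eta_0=\eta_t=1,\ \mathcal T(t)\ge1)\le\mathbb E\mathcal T(t)-\mathbb P(\eta_0=1,\ \eta_t=0)=\rho_+\big(O(\vartheta^2)+o(1)\big).$$
Hence
$$\mathbb P(k_+\tau>j\vartheta\mid u_0\in A_+)=a(\vartheta)^j+O(j\vartheta^2)+o(1).$$
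Take $\vartheta=s/j$, let $\varepsilon\to0$, and then let $j\to\infty$. The limit is $e^{-s}$, which proves convergence in law.

For the mean, take $\vartheta=1$. By (23), the semigroup killed on $A_-$ has norm at most $a_0^j$ at time $jt$, for a fixed $a_0<1$. Let $B=\{Jf>0\}$. Then $\rho(B)\sim\rho_+$, and (22) gives $\mathbb P(\eta_s=1,\ z_s\notin B)\le e^{-c/\varepsilon}\rho_+$. Distinguishing whether $z_{jt}\in B$, we obtain
$$\mathbb P(u_0\in A_+,\ \tau>jt)\le2\rho_+a_0^j+\min\big(e^{-c/\varepsilon}\rho_+,\,a_0^j\big).$$
The sum of the last term over $j$ is $O(\varepsilon^{-1}e^{-c/\varepsilon}\rho_+)$. So $k_+\tau$ is uniformly integrable as $\varepsilon\to0$, and $k_+\mathbb E\tau\to1$. ∎

## 7. Proofs of the corollaries

**Corollary 3.** For $L<2\pi$, the operator $S''(q)=-\Delta-1+3q^2$ is positive on functions of mean zero. At a critical point it annihilates $\partial_iq$, so $q$ is constant. The critical points are therefore $0$ and $\pm1$. By the mountain pass theorem, $\sigma=S(0)=0$. Thus (H) holds, with $\mathcal G=\{0\}$ and $\alpha=1$.

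The frequency in both directions is $\sim2\nu=k_+$. Inserting $S(\pm1)=-L^d/4$ and $W''(\pm1)-W''(0)=3$ gives the formula.

It remains to check that the target sets of [BL] are allowed. Let $\bar u$ be the mean of $u$. Since $S\ge0$ on functions of mean zero, $\pm\bar u\ge0$ on $\overline O_\pm$. So we may take $C_\pm=\{\pm\bar u\ge1-\delta\}$ for any $\delta\in(0,1)$. By Lemma 6(ii) with $s_1\le s$, the sets
$$A_\pm=\{|\bar u\mp1|\le\delta,\ \|u-\bar u\|_{H^{-s}}\le\varepsilon^{1/2-s}\}$$
have mass $\sim\frac12$ for every small $s>0$. These are closed versions of the sets in [BL]. ∎

**Corollary 4.** Let $\psi_N$ be $Q\tilde f$, normalised so that $[\psi_N,\psi_N]=1$. Then $\|\psi_N\|\le2$ and $\langle f,\psi_N\rangle\ge\frac12\sqrt{\rho_+\rho_-}$. For bounded continuous $F_1,F_2$, Theorem 1 gives
$$\Big|\langle F_1,e^{-tK}F_2\rangle-\int F_1\int F_2-e^{-\lambda_Nt}\langle F_1,\psi_N\rangle[\psi_N,F_2]\Big|\le Ce^{-ct}\|F_1\|\|F_2\|.$$

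Fix $\varepsilon$. Choose a countable $J$-invariant $\mathbb Q$-vector space of bounded continuous functions that contains $f$ and is dense in the limiting $L^2$ space. Along a subsequence, $\lambda_N\to\lambda$, and $\langle F,\psi_N\rangle\to\langle F,\psi\rangle$ on this space for some $\psi\in L^2$. Testing with $f$ shows that $\psi\ne0$.

The inequality passes to the limit, with the rank-one operator $Q_1=\psi\,[\psi,\cdot\,]$. Since $\lambda<c$,
$$Q_1=\lim_{t\to\infty}e^{\lambda t}(\mathsf P_t-1\otimes1).$$
The semigroup property then gives $Q_1^2=Q_1$. Theorem 2(a) is uniform in $N$, so $\lambda\sim k_++k_-$.

For the hitting time, let $A'_\pm$ be slightly larger concentric closed balls. The portmanteau theorem gives, for every $t$,
$$\limsup_N\mathbb P_N(u_0\in A_+,\ \tau_{A'_-}>t)\le\mathbb P_\infty(u_0\in A_+,\ \tau_{A_-}>t)\le\liminf_N\mathbb P_N(u_0\in A'_+,\ \tau_{A_-}>t).$$
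Theorem 2(c) applies to both outer terms, which gives the exponential law and the lower bound on the mean. The upper bound on the mean follows by integrating in $t$ and using Fatou's lemma. ∎
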